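\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
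\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\title[Hilbert's Tenth Problem using reciprocity laws]{Hilbert's Tenth Problem in abelian towers using reciprocity laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hilbert's Tenth Problem is undecidable over the ring of integers of every $\Z_p^d$-extension of every number field, for every prime $p$ and every $d\ge 3$. We prove the same for the maximal abelian pro-$p$ extension of a totally imaginary number field $k$, provided that $k$ embeds in $\Q_2$ and $2$ has even order modulo $p$. The proofs are unconditional, and use neither abelian varieties nor heights. We show that reciprocity laws make part of the Galois action diophantine, and then use that action to encode tilings and counter machines.
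\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Write $\oo_K$ for the ring of integers of a field $K$ of algebraic numbers. Mazur, Rubin and Shlapentokh \cite{MRS1} call $K$ \emph{big} if every positive integer divides the degree of some number field in $K$. They prove that if $K$ is not big, then $\Z$ is first-order definable in $\oo_K$, so that the first-order theory of $\oo_K$ is undecidable. Their formula begins with universal quantifiers, and it leaves open the corresponding question about equations.

\begin{question}
\label{q1}
For which non-big fields $K$ is Hilbert's Tenth Problem undecidable over $\oo_K$?
\end{question}

We prove undecidability for the towers of Iwasawa theory of dimension at least three over an arbitrary number field, and for a family of infinitely ramified abelian extensions.

\subsection{Hilbert's Tenth Problem}
By \emph{Hilbert's Tenth Problem over $\oo_K$} we mean the problem of deciding whether a finite system of polynomial equations with coefficients in $\Z$ has a solution in $\oo_K$. If $K$ is not algebraically closed, a system can be replaced by a single equation. A subset of $\oo_K^n$ is \emph{diophantine} if it is a projection of the solution set of a finite system with coefficients in $\oo_K$.

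\subsection{Brief history}
For number fields the problem is undecidable, by the theorem of Koymans and Pagano \cite{KP} and of Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}. The finite layers of certain $\Z_p$-extensions had been treated earlier by Iwasawa-theoretic methods \cite{RW,MuR}. Results of this kind do not pass to the union of a tower. Indeed, Rumely \cite{Ru} showed that the problem is decidable over the ring of all algebraic integers.

In infinite degree, the closest earlier results use diophantine stability. Work of Shlapentokh \cite{Sh}, together with theorems of Kato, Ribet and Rohrlich, shows that $\Z$ is diophantine over $\oo_K$ when $K$ is a finitely ramified abelian extension of $\Q$; see \cite[\S1]{MRS2}. The general criterion \cite[Theorem 1.1]{MRS2} has two requirements when $K$ has infinite degree. There must be an abelian variety of positive rank over a number field that keeps its rank over $K$, and $K$ must be totally real or quadratic over a totally real field. Our results require neither.

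Recent progress in other directions includes the first-order undecidability of $\oo_K$ for all abelian $K/\Q$ \cite{Sp,MRS3}, and preprints on Hilbert's Tenth Problem over the field $\Q$ \cite{OAI} and over totally real number fields \cite{BB}. We do not use any of these results.

\subsection{Abelian towers}
Our main theorem is proved in \S\ref{mainpf}.

\begin{theorem}
\label{thm:main}
Let $k$ be a number field, $p$ a prime, and $K/k$ a Galois extension with $\Gal(K/k)\cong\Z_p^d$, where $d\ge3$. Then Hilbert's Tenth Problem is undecidable over $\oo_K$.
\end{theorem}

There is no hypothesis on class groups, on Iwasawa invariants, or on the splitting of $p$, and Leopoldt's conjecture is not assumed.

\begin{corollary}
Let $k$ be a number field and $p$ a prime. Hilbert's Tenth Problem is undecidable over the rings of integers of the following fields.
\begin{enumerate}
\item The compositum of all $\Z_p$-extensions of $k$, if $k$ has at least two complex places.
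\item The ray class field of $k$ of conductor $p^\infty$, under the same condition.
\item The field $k(A[p^\infty])$, where $A/k$ is an abelian variety that over $\bar k$ has complex multiplication and is not isogenous to a power of an elliptic curve.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case the Galois group has an open subgroup isomorphic to some $\Z_p^d$. In (1) and (2), class field theory gives $d\ge r_2(k)+1$. In (3), $d$ is the dimension of the Mumford--Tate torus of $A$ \cite{Po}. This dimension is at least $2$, with equality only for powers of an elliptic curve.
\end{proof}

Our second theorem, proved in \S\ref{frob}, allows infinitely many ramified primes.

\begin{theorem}
\label{thm:max}
Let $k$ be a totally imaginary number field that embeds in $\Q_2$, and let $p$ be an odd prime modulo which $2$ has even order. Hilbert's Tenth Problem is undecidable over $\oo_K$ in each of the following cases.
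\begin{enumerate}
\item $K$ is the maximal abelian pro-$p$ extension of $k$.
\item $k$ is quadratic, and $K$ is any abelian pro-$p$ extension of $k$ containing the $\Z_p^2$-extension of $k$.
\end{enumerate}
\end{theorem}

For example, one can take $k=\Q(\sqrt{-7})$ and any $p\equiv\pm3\pmod 8$.

\subsection{Using reciprocity laws}
We do not construct a diophantine definition of $\Z$. We work instead with the places of the tower above one prime. These form a torsor under a quotient of the Galois group, and open and closed sets of them correspond to ideals.

Suppose an ideal $\fa$ lies in the same generalized ray class as an ideal supported above an auxiliary prime $\fr$. This is a diophantine condition. The Frobenius element of $\fr$ fixes every place above $\fr$, so it fixes the class of $\fa$. If the class determines the ideal, then it fixes $\fa$. In this way we define, on a copy of $\Z_p^2$, the sets that depend only on $x$, only on $y$, or only on $y-x$. These three families are enough to express a tiling problem.

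For Theorem \ref{thm:max} we use the quadratic reciprocity law to transport the Frobenius automorphism at one prime above $2$ to the residue ring at another.

Several ingredients are borrowed. We choose auxiliary primes as in the theory of Euler and Kolyvagin systems \cite{MR}. The use of a norm in Lemma \ref{nonempty} follows the use of non-bigness in \cite{MRS1}. The self-duality argument of \S\ref{frob} comes from the study of unit signatures \cite{AF,DV,BVV}. The problems in \S\ref{comb} are variants of known ones; compare \cite{Ha} for addition with unary predicates and \cite{PSW} for difference equations.

\section{Diophantine conditions on ideals}

Let $K$ be a field of algebraic numbers. Diophantine sets are closed under finite unions and intersections, and the condition $x\ne0$ is diophantine by a lemma of Denef (\cite{Den}; see \cite[\S4]{MRS2} for infinite degree). The next lemma allows us to use finitely many fixed constants and fixed finite extensions.

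\begin{lemma}
\label{reduce}
\begin{enumerate}
\item Let $k\subset K$ be a number field. Solvability in $\oo_K$ of systems with coefficients in $\oo_k$ reduces to Hilbert's Tenth Problem over $\oo_K$.
\item Let $L/K$ be finite. In a suitable $K$-basis of $L$, the ring $\oo_L$ is a diophantine subset of $\oo_K^{[L:K]}$. Hence Hilbert's Tenth Problem over $\oo_L$ reduces to the problem over $\oo_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K$ as an increasing union of number fields $k_n\supset k$. An embedding $k\to K$ that extends to every $k_n$ extends to an embedding $K\to K$ by K\"onig's lemma, and the latter is an automorphism. So for some $n$, every embedding $k_n\to K$ agrees on $k$ with an automorphism of $K$. Introduce unknowns for the images of a $\Z$-basis of $\oo_{k_n}$, and equations saying that they define a ring homomorphism. Expressing the coefficients of a system in these unknowns proves (1).

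For (2), write $L=K(\beta)$ with $\beta\in\oo_L$. There is a nonzero $D\in\Z$ with $D\oo_L\subset\oo_K[\beta]$. An element $D^{-1}\sum x_i\beta^i$ is integral if and only if its characteristic polynomial has coefficients in $\oo_K$, and this is a diophantine condition on the $x_i$.
\end{proof}

By an \emph{ideal of $K$} we mean a nonzero finitely generated fractional ideal. Every ideal comes from a number field in $K$, so it is a quotient of two integral ideals, each having two generators. In terms of generators, equalities and divisibilities between sums and products of ideals are diophantine. So is the condition that an ideal be prime to a given integral ideal $\ff$. The multiplicative congruence $x\equiv1\pmod{\ff}$ is also diophantine, since it says that $x$ is a quotient of two nonzero elements of $1+\ff$. We may therefore speak of diophantine sets of ideals.

\begin{lemma}
\label{nonempty}
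Let $F$ be a totally imaginary number field, $L/F$ an abelian pro-$p$ extension, and $\fq$ a prime of $F$ unramified in $L$. The set of integral divisors $\fc\ne(1)$ of $\fq\oo_L$ is diophantine over $\oo_L$.
\end{lemma}

\begin{proof}
Fix a prime $\ell\ne p$. By the Grunwald--Wang theorem \cite[\S9.2]{NSW} there is a cyclic extension $F'/F$ of degree $\ell$ in which $\fq$ is inert. Let $\ff$ be its conductor and $\psi$ its Artin map, with values in $\Z/\ell\Z$ and normalized by $\psi(\fq)=1$. If $\fa$ is an ideal prime to $\ff$ that comes from a finite extension $E$ of $F$ in $L$, put
$$
\nu(\fa):=[E:F]^{-1}\psi(N_{E/F}\fa)\in\Z/\ell\Z.
$$
This does not depend on $E$. By Artin reciprocity for the extensions $EF'/E$, we have $\nu(\fa)=0$ if and only if $\fa=(x)N_{LF'/L}\fb$, where $x\equiv1\pmod\ff$ and $\fb$ is an ideal of $LF'$ prime to $\ff$. The norm is a product of $\ell$ conjugates, so the kernel of $\nu$ is diophantine by Lemma \ref{reduce}(2).

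We have $\nu(\fq)=1$, and the value of $\nu$ on a prime of $E$ above $\fq$ is a power of $p$, hence nonzero. Thus $\fc\ne(1)$ if and only if $\fc$ has an integral divisor $\fc'$ with $\nu(\fc'\fq^{-j})=0$ for some $j$ with $0<j<\ell$.
\end{proof}

\section{Two undecidable problems}
\label{comb}

\begin{lemma}
\label{tiling}
Fix a prime $p$. The following problem is undecidable. Given a finite set $T$ and subsets $T_0\subset T$ and $R_1,R_2\subset T^2$, decide whether there are $s_1,s_2\in\Z_p$ and a locally constant function $f:\Z_p\to T$, taking some value in $T_0$, such that
\begin{equation}
\label{shift}
(f(x),f(x+s_i))\in R_i\quad\text{for all $x\in\Z_p$ and $i=1,2$.}
\end{equation}
\end{lemma}

\begin{proof}
A \emph{framed picture} is a nonempty finite rectangular array of letters from a finite alphabet, surrounded by a border of blanks. It is undecidable, given a set $T$ of $2\times2$ blocks of letters and blanks, whether some framed picture has all of its $2\times2$ blocks in $T$. This is the emptiness problem for local picture languages \cite{GR}.

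Without changing the answer, we add the blank block to $T$, and delete every block in which the positions of the letters do not form a product of a set of rows and a set of columns. Let $R_1$ and $R_2$ say that the second block overlaps the first correctly when placed one step to the right, respectively one step up. Let $T_0$ consist of the blocks whose only letter is at the upper right.

Suppose a picture exists. Let $N$ be a power of $p$ larger than both side lengths of its frame. Define $w$ on $\Z/N^2\Z$ by letting $w(i+Nj)$ be the $(i,j)$ letter of the picture, and letting $w$ be blank elsewhere. The array $w(i+Nj)$ on $\Z^2$ consists of copies of the picture, any two of which are displaced by at least $N$ in some coordinate. So all its blocks lie in $T$. Take $s_1=1$ and $s_2=N$, and let $f(x)$ be the block formed by $w(x)$, $w(x+1)$, $w(x+N)$ and $w(x+N+1)$.

Conversely, suppose \eqref{shift} holds and $f(x_0)\in T_0$. The blocks $f(x_0+is_1+js_2)$ fit together into an array on $\Z^2$ that is periodic in both coordinates. We may assume it has a letter at $(0,0)$ and blanks at $(-1,0)$ and $(0,-1)$. By periodicity there are least $a,b>0$ such that $(a,0)$ and $(0,b)$ are blank. The product condition shows that the maximal horizontal runs of letters through two vertically adjacent letters occupy the same columns. Hence each of the rows $0,\dots,b-1$ has $[0,a)$ as a maximal run, and rows $-1$ and $b$ are blank in these columns. The four corners are blank by the product condition again. This gives a framed picture.
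\end{proof}

It is undecidable whether a two-counter machine started with empty counters halts \cite[Chapter 14]{Mi}. An instruction either increments a counter, or tests a counter and decrements it if it is nonzero, and then passes to a specified state. We may assume that no instruction passes to the initial state $0$.

\begin{lemma}
\label{counter}
From such a machine $M$ one can compute a system $\cS_M$, consisting of polynomial equations over $\F_2$ in unknowns and their images under a symbol $\sigma$, and one inequation $e_0\ne0$ on an idempotent unknown, with the following properties. Let $\cR$ be a finite product of finite fields of characteristic $2$, with an automorphism $\sigma$.
\begin{enumerate}
\item If $\cS_M$ has a solution in $(\cR,\sigma)$, then $M$ halts.
\item If $M$ halts, there is a $b$ depending only on $M$ such that $\cS_M$ has a solution whenever some maximal ideal of $\cR$ has a $\sigma$-orbit and a residue field both of size greater than $b$.
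\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\cR$, the equations $zx=0$ and $z+xu=1$ determine the idempotent $z$ that equals $1$ in exactly those residue fields where $x=0$. So equations with extra unknowns can say that a given quantifier-free condition holds in every residue field.

Use unknowns $\alpha,c_1,c_2$, and one unknown $e_i$ for each state $i$. Require $e_0\ne0$, and require the following in every residue field.
\begin{itemize}
\item $\alpha\ne0$, each $e_i$ is $0$ or $1$, and at most one $e_i$ is $1$.
\item If $e_0=1$, then $c_1=c_2=1$.
\item If $e_i=1$ for a non-halting state $i$, then $\sigma\alpha=\alpha$, and the values of $\sigma c_1$, $\sigma c_2$ and the $\sigma e_j$ result from applying instruction $i$.
\end{itemize}
Here a counter is tested by comparing it with $1$, and is decremented by dividing it by $\alpha$. It is incremented by multiplying it by $\alpha$, and the result of an increment is required to differ from $1$.

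Given a solution, choose a homomorphism $\rho:\cR\to\bar\F_2$ with $\rho(e_0)=1$. By induction, as long as $M$ has not halted, $\rho\sigma^n$ records its configuration at time $n$. That is, $\rho\sigma^n(e_i)=1$ for the current state $i$, and $\rho\sigma^n(c_j)=\rho(\alpha)^{m_j}$, where the counter value $m_j$ is smaller than the order of $\rho(\alpha)$. Since $\sigma$ has finite order and state $0$ never recurs, $M$ halts.

For (2), suppose $M$ halts at time $t$ and take $b=t+2$. Let $\rho$ be reduction modulo the given maximal ideal. The maps $\rho\sigma^n$ with $0\le n\le t$ have distinct kernels. We can therefore prescribe the values of the unknowns under these maps to follow the computation, with $\rho(\alpha)$ a generator of the multiplicative group. In all other residue fields put $\alpha=1$ and $e_i=0$ for every $i$.
\end{proof}

\section{Defining invariance under Frobenius}
\label{inv}

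In this section $k$ is totally imaginary and $G:=\Gal(K/k)\cong\Z_p^d$ with $d\ge3$. The extension $K/k$ is unramified outside $p$. Put $\Lambda:=\Z_p[[G]]$ and $\Omega:=\F_p[[G]]$, and view their elements as measures on $G$. ``Diophantine'' means diophantine over $\oo_K$, with finite extensions of $K$ written in coordinates.

\subsection{A module of characters}
Let $F/k$ be a finite extension linearly disjoint from $K$. Let $F_n$ be the subfield of $FK$ fixed by $G^{p^n}$, and let $G_{F,p}$ be the Galois group of the maximal extension of $F$ unramified outside $p$. By Shapiro's lemma,
$$
Z_F:=H^1(G_{F,p},\Lambda)=\varprojlim_n\Hom(G_{F_n,p},\Z_p),
$$
the limit being taken under corestriction. Let $J_{FK}$ be the union of the idele groups of the $F_n$. Corestriction is dual to the inclusion of idele class groups. So $Z_F$ is the group of homomorphisms $J_{FK}\to\Z_p$ that are continuous on each layer and trivial on principal ideles. In the same way, $H^1(G_{F,p},\Lambda/p^a)$ is the group of such homomorphisms with values in $\Z/p^a\Z$ that are unramified outside $p$. All of these can be evaluated on ideals prime to $p$.

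For a prime $v\mid p$ of $F$, let $U_v\subset J_{FK}$ be the union of the semilocal unit groups above $v$. Let $Z_v$ be the group of homomorphisms $U_v\to\Z_p$ continuous on each layer. By local class field theory, $Z_v$ is a quotient of $H^1(F_v,\Lambda)$.

We use the standard finiteness theorems and Euler characteristic formulas for these cohomology groups \cite{Gr,Ne}. The $\Lambda$-modules $H^i(G_{F,p},\Lambda)$ and $H^i(F_v,\Lambda)$ are finitely generated and vanish for $i>2$. The alternating sums of their ranks are $-r_2(F)$ and $-[F_v:\Q_p]$, respectively. The local $H^0$ and $H^2$ have rank at most $1$. Hence
\begin{equation}
\label{ranks}
\rank Z_F\ge r_2(F),\qquad \rank Z_v\le[F_v:\Q_p]+2.
\end{equation}

Fix an integer $m$ prime to $p$ and larger than both $\rank Z_k$ and $[k:\Q]+2$. By weak approximation on the coefficients of a polynomial, choose $F/k$ of degree $m$ such that
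\begin{itemize}
\item its Galois closure $\tilde F$ has group $S_m$,
\item every prime above $p$ splits completely in $\tilde F$, and
\item some prime not above $p$ has inertia group generated by a transposition.
\end{itemize}
The quadratic subextension of $\tilde F/k$ is then ramified outside $p$, so $\tilde F\cap K=k$. Put $L:=FK$.

For a set $\Sigma$ of primes of $F$ above $p$, let $Z(\Sigma)$ be the kernel of the map
$$
Z_F\longrightarrow N_\Sigma:=Z_k\oplus\bigoplus_{v\in\Sigma}Z_v
$$
given by restriction to $J_K$ and to the $U_v$. Since $r_2(F)\ge m$, we have $Z(\emptyset)\ne0$ by \eqref{ranks}. If $\Sigma$ contains all primes above $p$, then $Z(\Sigma)=0$, because each $F_n$ has finite class number. Fix a maximal $\Sigma$ with $Z(\Sigma)\ne0$, and put $Z:=Z(\Sigma)$. Then $Z$ injects into $Z_v$ for a prime $v\mid p$ outside $\Sigma$, so
\begin{equation}
\label{small}
e:=\rank Z\le[k:\Q]+2<m.
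\end{equation}
Also $Z\cap pZ_F=pZ$, since $N_\Sigma$ has no $p$-torsion.

\begin{definition}
An ideal $\fa$ of $L$ prime to $p$ is \emph{null} if $z(\fa)\equiv0\pmod p$ for every $z\in Z$.
\end{definition}

The null ideals form a group that is stable under $G=\Gal(L/F)$.

\begin{proposition}
\label{null}
The set of null ideals is diophantine.
\end{proposition}

\begin{proof}
For $a\ge1$, let $\fm$ be the part of $p^{a+2}\oo_F$ supported outside $\Sigma$. Let $P_a$ be the group of ideals $(x)\fb\fc^{p^a}$, where $x\in L^\times$ satisfies $x\equiv1\pmod\fm$, $\fb$ is an ideal of $K$, $\fc$ is an ideal of $L$, and all three are prime to $p$. This is a diophantine set. We show that for large $a$, an ideal $\fa$ prime to $p$ is null if and only if $\fa^{p^{a-1}}\in P_a$.

The group of ideals prime to $p$ modulo $P_a$ is the direct limit of the ray class groups of the $F_n$ of modulus $\fm$, taken modulo $p^a$-th powers and the classes of ideles from the corresponding layers of $K$. In any finite extension of $\Q_p$, a unit congruent to $1$ modulo $p^{a+2}$ is a $p^a$-th power. So the Pontryagin dual of this direct limit is the group $Z^{(a)}$ of elements of $H^1(G_{F,p},\Lambda/p^a)$ that vanish on $J_K$ and on $U_v$ for $v\in\Sigma$. Thus $\fa^{p^{a-1}}\in P_a$ if and only if $y(\fa)\equiv0\pmod p$ for all $y\in Z^{(a)}$. Elements of $Z$ reduce to elements of $Z^{(a)}$. It remains to show that for large $a$, each $y\in Z^{(a)}$ is congruent modulo $p$ to an element of $Z$.

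Choose $b$ such that $p^b$ kills the $p$-power torsion of $H^2(G_{F,p},\Lambda)$, and let $a>b$. The obstruction to lifting $y$ to $Z_F$ is a $p^a$-torsion class in this group. The obstruction to lifting $y \bmod p^{a-b}$ is $p^b$ times that class, so it vanishes. Hence $y\equiv z\pmod{p^{a-b}}$ for some $z\in Z_F$.

Let $I$ be the image of $Z_F$ in $N_\Sigma$. The image of $z$ lies in $I\cap p^{a-b}N_\Sigma$. By the Artin--Rees lemma this intersection is contained in $pI$ when $a$ is large. Then $z\in Z+pZ_F$, as required.
\end{proof}

\subsection{Values at Frobenius elements}
Let $S$ consist of the primes of $k$ that divide $p$ or ramify in $\tilde F$, and let $k_S$ be the maximal extension unramified outside $S$. Let
$$
\cG\supset\cG_F\supset\cH\supset\cN
$$
be the Galois groups of $k_S$ over $k$, $F$, $\tilde F$ and $\tilde FK$. The map $\cH\to G$ is surjective with kernel $\cN$. We represent elements of $Z$ by cocycles $\cG_F\to\Lambda$.

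Let $\fq$ be a prime of $F$ not above $S$, and $w$ a place of $k_S$ above $\fq$. Let $h\in\cG_F$ be its Frobenius element and $\phi$ the image of $h$ in $G$. The map $g\mapsto g^{-1}w|_L$ identifies $G/\overline{\langle\phi\rangle}$ with the set of places of $L$ above $\fq$. Ideals supported above $\fq$ then become locally constant functions $f:G/\overline{\langle\phi\rangle}\to\Z$, and
\begin{equation}
\label{integral}
z(f)=\int_G f\;dz(h).
\end{equation}
To see this, let $t$ be the order of $\phi$ in $G/G^{p^n}$, and let $\tilde g\in\cG_F$ lift $g$. The prime of $F_n$ below $g^{-1}w|_L$ has Frobenius element $\tilde g^{-1}h^t\tilde g$. Under Shapiro's isomorphism, the value of $z$ on this element is the coefficient of the identity in
$$
g^{-1}(1+\phi+\dots+\phi^{t-1})z(h)\in\Z_p[G/G^{p^n}].
$$
This is the mass that $z(h)$ gives to the coset $g\langle\phi\rangle G^{p^n}$, which proves \eqref{integral}.

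The Koszul complex shows that $H^i(G,\Omega)=0$ for $i<d$. Since $\cG_F/\cN\cong G\times S_{m-1}$, it follows that $H^1(\cG_F/\cN,\Omega)=0$. So restriction gives injections
\begin{equation}
\label{res}
Z/pZ\hookrightarrow H^1(\cG_F,\Omega)\hookrightarrow\Hom(\cN,\Omega).
\end{equation}
Thus $Z/pZ$ is a nonzero torsion-free $\Omega$-module. Its rank is $e$, because $Z$ has no $p$-torsion and so becomes free over the discrete valuation ring $\Lambda_{(p)}$. In particular $e\ge1$. Fix cocycles $z_1,\dots,z_e$ with values in $\Omega$ representing independent elements of $Z/pZ$. Fix also a nonzero $\delta\in\Omega$ with
\begin{equation}
\label{delta}
\delta\cdot(Z/pZ)\subset\Omega z_1+\dots+\Omega z_e.
\end{equation}

Choose representatives $\tau_1,\dots,\tau_m\in\Gal(k_S/K)$ for $\cG_F\backslash\cG$. If a prime of $k$ has a Frobenius element $h\in\cH$, then the $m$ primes of $F$ above it have Frobenius elements $\tau_ih\tau_i^{-1}$, and these all have the same image in $G$. For $h\in\cH$ define the $m\times e$ matrix
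$$
M(h):=\bigl(z_j(\tau_ih\tau_i^{-1})\bigr)_{i,j}.
$$
Let $D(h)\in\Omega$ be $\delta$ times the determinant of its first $e$ rows. This is a continuous function of $h$.

\begin{lemma}
\label{fullrank}
The set $\cM:=M(\cN)$ is an $\Omega$-module, and there is an $n_0\in\cN$ with $D(n_0)\ne0$.
\end{lemma}

\begin{proof}
On $\cN$ the map $M$ is a continuous homomorphism. Conjugation by $h\in\cH$ multiplies its values by the image of $h$ in $G$, so $\cM$ is an $\Omega$-module. Conjugation by $\Gal(k_S/K)$ permutes the rows, through the full group $S_m$. The corestriction of each $z_j$ to $\cG$ is trivial, since $Z$ vanishes on $J_K$. Therefore every column of a matrix in $\cM$ has sum zero.

Let $\kappa$ be the fraction field of $\Omega$. We claim that the differences of two rows of a matrix in $\cM$ span $\kappa^e$ as the matrix varies. Otherwise there is a nonzero $c\in\Omega^e$ such that, for each $n\in\cN$, the entries of $M(n)c$ are all equal. They have sum zero and $p\nmid m$, so they vanish. Then $\sum c_jz_j$ vanishes on $\cN$, contradicting \eqref{res}.

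Subtracting from a matrix its image under a transposition leaves a matrix with two opposite rows and zeros elsewhere. By the claim and the action of $S_m$, the space $\cM\otimes\kappa$ contains every matrix of this form. So it contains every matrix with zero column sums. Since $m>e$, one of these has the identity matrix as its first $e$ rows. Now clear denominators.
\end{proof}

Put $\theta_0:=D(n_0)$. A \emph{linear form} on $G$ is a nonzero continuous homomorphism $\lambda:G\to\Q_p$. It induces a surjective ring homomorphism $\lambda_*:\Omega\to\F_p[[\lambda(G)]]\cong\F_p[[X]]$.

\begin{lemma}
\label{generic}
\begin{enumerate}
\item The condition $\lambda_*\theta\ne0$ is open in the pair $(\lambda,\theta)$. For fixed $\theta\ne0$ it holds for a dense set of $\lambda$. These assertions hold for any group $\Z_p^r$ with $r\ge1$ in place of $G$.
\item Suppose finitely many linear forms $\lambda$ satisfy $\lambda_*\theta_0\ne0$. Then every $g\in G$ has a lift $h\in\cH$ such that $\lambda_*D(h)\ne0$ for all of them.
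\end{enumerate}
\end{lemma}

\begin{proof}
The condition in (1) says that $\theta$ gives nonzero mass to $\lambda^{-1}(B)$ for some ball $B$. This set and its mass are unchanged by small changes of $\lambda$ and $\theta$, which gives openness.

For density, scale a given form so that it takes the values $1,0,\dots,0$ on a basis $\gamma_1,\dots,\gamma_r$, and put $X_i:=\gamma_i-1$. The form with values $1,p^{b_2},\dots,p^{b_r}$ induces the substitutions $X_i\mapsto X_1^{p^{b_i}}$. By unique factorization, a nonzero power series is divisible by $X_i-X_1^{p^b}$ for only finitely many $b$. So we can choose the $b_i$ one after another, as large as we like, keeping the series nonzero.

For (2), let $h$ be any lift of $g$. For each $t\in\Omega$ there is an $n\in\cN$ with $M(n)=tM(n_0)$, and then $M(nh)=tM(n_0)+M(h)$. Thus $\lambda_*D(nh)$ is a polynomial in $\lambda_*t$ with leading coefficient $\lambda_*\theta_0$. The values of $t$ to be avoided lie in finitely many cosets of closed subgroups of infinite index in $\Omega$. These have Haar measure zero.
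\end{proof}

\subsection{Choosing the primes}
We first choose a prime above which ideals are determined by their classes.

\begin{proposition}
\label{inject}
There are a prime $\fq$ of $F$ not above $S$, with Frobenius element $\phi\in G$, and an open subgroup $U$ of $Y:=G/\overline{\langle\phi\rangle}$, such that:
\begin{enumerate}
\item $Y\cong\Z_p^{d-1}$, and $\theta_0$ has nonzero image in $\F_p[[Y]]$;
\item if $f:Y\to\Z$ is supported in $U$ and defines a null ideal, then $f\equiv0\pmod p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using Lemma \ref{generic}, choose $\lambda$ with $\lambda_*\theta_0\ne0$, an element $g\in\ker\lambda$ outside $G^p$, and a lift $h\in\cH$ of $g$ with $\lambda_*D(h)\ne0$. By the Chebotarev theorem there are Frobenius elements $h'\in\cH$ of primes of $k$ arbitrarily close to $h$. The image $\phi$ of $h'$ is close to $g$, so it is killed by a form $\lambda'$ close to $\lambda$. By openness we may assume that $\phi\notin G^p$ and that $\lambda'_*$ kills neither $\theta_0$ nor $D(h')$. This gives (1).

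Some entry of $M(h')$ has nonzero image $\mu\in\F_p[[Y]]$. Let $\fq$ be the prime of $F$ corresponding to its row, with Frobenius element $h_\fq\in\cH$. Then $\mu$ is the image of $z(h_\fq)$ for some $z\in Z$. The measure $\mu$ gives nonzero mass to a coset of some open subgroup $U$. After multiplying $z$ by an element of $G$, we may assume $\mu(U)\ne0$. The restriction $\mu|_U$ is then a unit of the local ring $\F_p[[U]]$.

Let $f$ be as in (2). Applying \eqref{integral} to the multiples of $z$ shows that $f \bmod p$ has integral zero against every element of $\F_p[[U]]\cdot\mu|_U=\F_p[[U]]$. So it vanishes.
\end{proof}

Fix $\fq$, $h_\fq$ and $U$. For an open and closed set $A\subset U$, let $\fq_A$ be the divisor of $\fq\oo_L$ given by the characteristic function of $A$.

\begin{definition}
Let $\fr\notin S$ be a prime of $k$. We say that $A$ is \emph{linked to $\fr$} if $\fq_A\fb$ is null for some integral ideal $\fb$ dividing $\fr^{p-1}\oo_L$.
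\end{definition}

By Proposition \ref{null}, this is a diophantine condition on $\fq_A$.

\begin{proposition}
\label{link}
Suppose $\fr$ has a Frobenius element $h\in\cH$ whose image $u\in Y$ lies in $U$.
\begin{enumerate}
\item If $A$ is linked to $\fr$, then $A$ is invariant under translation by $u$.
\item Let $\lambda$ be a linear form on $Y$ with $\lambda(u)=0$ and $\lambda_*D(h)\ne0$. If $A$ is a union of fibers of $\lambda|_U$, then $A$ is linked to $\fr$.
\end{enumerate}
\end{proposition}

\begin{proof}
The image $\phi_\fr\in G$ of $h$ fixes every place of $L$ above $\fr$. So if $\fq_A\fb$ is null, then so is
$$
\phi_\fr(\fq_A\fb)/(\fq_A\fb)=\phi_\fr(\fq_A)/\fq_A.
$$
This ideal is given by a function supported in $U$ with values in $\{0,1,-1\}$. It is trivial by Proposition \ref{inject}(2), which proves (1).

For (2), let $N\subset G$ be the inverse image of $\ker(\lambda|_U)$, and put $\Omega':=\F_p[[G/N]]$. Then $G/N\cong\Z_p\times B$ for a finite $p$-group $B$, so $\Omega'$ embeds in the local ring $\F_p((X))[B]$. Since $\lambda_*D(h)\ne0$, the element $D(h)$ is a unit of that local ring. Hence neither $\delta$ nor the top minor of $M(h)$ is a zero divisor in $\Omega'$.

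Define $\Lambda$-linear maps $\alpha:Z\to\Omega'$ and $\beta:Z\to(\Omega')^m$ by
$$
\alpha(z):=z(h_\fq),\qquad \beta(z):=\bigl(z(\tau_ih\tau_i^{-1})\bigr)_i.
$$
They do not depend on the choice of cocycles, because $N$ contains $\phi$ and $\phi_\fr$. Suppose $\beta(z)=0$. By \eqref{delta} we can write $\delta z=\sum c_jz_j$ in $Z/pZ$. Then $M(h)c=0$ over $\Omega'$, so every $c_j$ vanishes in $\Omega'$. It follows that $\delta\alpha(z)=0$, and so $\alpha(z)=0$.

The characteristic function $1_A$ factors through $G/N$. By what we have just shown, the functional $z\mapsto\int1_A\,d\alpha(z)$ factors continuously through the compact module $\beta(Z)$. By Pontryagin duality it extends to $(\Omega')^m$. So there are locally constant functions $f_i:G/N\to\{0,\dots,p-1\}$ such that
$$
\int1_A\,d\alpha(z)+\sum_{i=1}^m\int f_i\,d\beta(z)_i=0\quad\text{for all $z\in Z$.}
$$
Let $\fb$ be given by $f_i$ above the $i$-th prime of $F$ over $\fr$. Then $\fq_A\fb$ is null by \eqref{integral}.
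\end{proof}

\begin{theorem}
\label{three}
There is a continuous surjective homomorphism $(x,y):U\to\Z_p^2$ such that, for each $\lambda\in\{x,\,y,\,y-x\}$, the set of ideals
$$
\cB_\lambda:=\{\fq_{\lambda^{-1}(C)} : \text{$C\subset\Z_p$ open and closed}\}
$$
is diophantine.
\end{theorem}

\begin{proof}
A linear form on $U$ extends uniquely to $Y$. By Proposition \ref{inject}(1) and Lemma \ref{generic}(1), we can choose coordinates on $U\cong\Z_p^{d-1}$, the first two being $x$ and $y$, such that none of
$$
\lambda_1:=x,\qquad\lambda_2:=y,\qquad\lambda_3:=y-x
$$
kills $\theta_0$. Put $u_1:=(0,1,0,\dots,0)$, $u_2:=(1,0,0,\dots,0)$ and $u_3:=(1,1,0,\dots,0)$. Let $u_4,\dots,u_d$ be the remaining standard basis vectors. Then
\begin{equation}
\label{kernels}
\ker(\lambda_i|_U)=\Z_pu_i+\Z_pu_4+\dots+\Z_pu_d\qquad(i=1,2,3).
\end{equation}
By Lemma \ref{generic}(2), each $u_j$ has a lift $h_j\in\cH$ with $(\lambda_i)_*D(h_j)\ne0$ for $i=1,2,3$.

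Replace each $h_j$ by a nearby Frobenius element of a prime $\fr_j$ of $k$, and replace $u_j$ by its image. If the changes are small, then $u_2,u_1,u_4,\dots,u_d$ is still a basis of $U$. Replace $x$ and $y$ by the first two coordinates for this basis, each scaled to take the value $1$ on $u_3$. Then \eqref{kernels} holds again. The forms $\lambda_i$ have moved only slightly, so the nonvanishing conditions persist.

By Proposition \ref{link} and \eqref{kernels}, $\cB_{\lambda_i}$ is exactly the set of divisors $\fq_A$ of $\fq_U$ such that $A$ is linked to each of $\fr_i,\fr_4,\dots,\fr_d$.
\end{proof}

\section{Proof of the main theorem}
\label{mainpf}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{reduce}(2) we may adjoin $\sqrt{-1}$ to $k$ and $K$, so \S\ref{inv} applies. The choices made there depend only on $K/k$, and the resulting diophantine definitions involve finitely many constants.

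Let $T,T_0,R_1,R_2$ be as in Lemma \ref{tiling}, and let $R_0\subset T^2$ be the diagonal. Consider the following conditions on ideals $\fa_t,\fb_t$ (for $t\in T$) and $\fc_0,\fc_1,\fc_2$ of $L$:
\begin{gather}
\label{s1}
\fa_t\in\cB_x,\qquad\fb_t\in\cB_y,\qquad\prod_{t\in T}\fa_t=\prod_{t\in T}\fb_t=\fq_U,\\
\label{s2}
\fc_i\in\cB_{y-x},\qquad\fc_i\ne(1),\qquad\prod_{t\in T_0}\fa_t\ne(1),\\
\label{s3}
\fa_t+\fb_{t'}+\fc_i=(1)\quad\text{whenever $(t,t')\notin R_i$.}
\end{gather}
By Theorem \ref{three} and Lemmas \ref{reduce} and \ref{nonempty}, we can compute from $T,T_0,R_1,R_2$ a system with coefficients in $\Z$ that is solvable in $\oo_K$ if and only if these conditions can be satisfied.

Ideals satisfying \eqref{s1} amount to two locally constant functions $f,g:\Z_p\to T$, where $\fa_t$ corresponds to the set $f(x)=t$ and $\fb_t$ to the set $g(y)=t$. Condition \eqref{s2} provides nonempty open and closed sets $C_0,C_1,C_2\subset\Z_p$, and says that $f$ takes a value in $T_0$. Since $U\to\Z_p^2$ is surjective, \eqref{s3} says that
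$$
(f(x),g(x+c))\in R_i\quad\text{for all $x\in\Z_p$ and $c\in C_i$.}
$$

Given such data, choose $c_i\in C_i$. Then $g(x+c_0)=f(x)$ for all $x$, so \eqref{shift} holds with $s_i=c_i-c_0$. Conversely, let $f,s_1,s_2$ be as in Lemma \ref{tiling}, with $f$ of period $p^n$. Then we can take $g=f$, $C_0=p^n\Z_p$ and $C_i=s_i+p^n\Z_p$ for $i=1,2$.

Thus the problem of Lemma \ref{tiling} reduces to Hilbert's Tenth Problem over $\oo_K$.
\end{proof}

\section{Defining Frobenius in infinitely ramified extensions}
\label{frob}

Let $k$ and $p$ be as in Theorem \ref{thm:max}, and let $K/k$ be an abelian pro-$p$ extension with group $G$. In this section $L$ denotes a finite extension of $k$ in $K$. Let $\fl_1,\dots,\fl_r$ be the primes of $k$ above $2$, where $k_{\fl_1}=\Q_2$. Since $\Z_2^\times$ has no quotient of order $p$, the prime $\fl_1$ is unramified in $K$. Put $\cR(L):=\oo_L/\fl_1\oo_L$, and let $\cR$ be the union of these rings.

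\subsection{Quadratic reciprocity}
Let $V(L)$ be $(\oo_L/4\oo_L)^\times$ modulo squares, written additively. It has dimension $[L:\Q]$ over $\F_2$. The product of the Hilbert symbols at the primes above $2$ is a nondegenerate $G$-invariant symmetric pairing on $V(L)$. The components $V_j(L)$ above the $\fl_j$ are mutually orthogonal. The map $a\mapsto1+2a$ identifies $\cR(L)$ with $V_1(L)$.

Let $W(L)\subset V(L)$ be the image of the set of $x\in\oo_L$ prime to $2$ such that $(x)$ is the square of an ideal. Then
\begin{equation}
\label{lagr}
W(L)=W(L)^\perp
\end{equation}
by \cite[\S6]{DV}. We recall the reason. Since $L$ is totally imaginary, $W(L)$ is isotropic by Hilbert reciprocity. The square classes with even valuation everywhere form a space of dimension $r_2(L)+\rho$, where $\rho$ is the $2$-rank of the class group. Those with trivial image in $V(L)$ correspond to unramified quadratic extensions and form a subspace of dimension $\rho$. So $\dim W(L)=r_2(L)=\frac12\dim V(L)$.

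All degrees in $K/k$ are odd, so the maps $V(L)\to V(L')$ for $L\subset L'$ are injective and preserve the pairing. Write $V$, $V_j$ and $W$ for the unions, and identify $V_1$ with $\cR$. In terms of representatives in $\oo_K$, equality in $V$, the projections to the $V_j$, this identification, and the subgroup $W$ are all diophantine.

For $J\subset\{2,\dots,r\}$, write $J^c$ for its complement in $\{2,\dots,r\}$, and put
$$
V_J:=\bigoplus_{j\in J}V_j,\qquad W_J:=W\cap(V_1\oplus V_J).
$$
Let $P_J\subset V_1$ be the projection of $W_J$. This is a diophantine $G$-submodule.

\begin{lemma}
\label{alt}
\begin{enumerate}
\item If $J\cap J'=\emptyset$, then $P_J\cap P_{J'}=0$. In particular $P_\emptyset=0$.
\item Every simple $G$-submodule of $V_1$ is contained in $P_J$ or in $P_{J^c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma:=\Gal(L/k)$. Since $2$ has even order modulo $p$, some power $2^i$ is congruent to $-1$ modulo the exponent of $\Gamma$. So the involution of $\F_2[\Gamma]$ induced by inversion is $\theta\mapsto\theta^{2^i}$, and it fixes every idempotent. Hence $V(L)$ is the orthogonal sum of the spaces $\epsilon V(L)$, where $\epsilon$ runs over the primitive idempotents.

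By the normal basis theorem, $V_1(L)\cong\F_2[\Gamma]$. Its simple submodules are therefore the $\epsilon V_1(L)$, and the pairing is nondegenerate on each of them. Thus $V_1$ has no nonzero totally isotropic submodule. If $J$ and $J'$ are disjoint, then $P_J$ is orthogonal to $P_{J'}$ by \eqref{lagr}. This proves (1).

For (2), suppose $\epsilon V_1(L)\not\subset P_J$. By simplicity, every element of $\epsilon W(L)\cap(V_1\oplus V_J)$ has first component zero. So $\epsilon V_1(L)$ lies in the orthogonal complement of this intersection in $\epsilon V(L)$. By \eqref{lagr} that complement is $\epsilon W(L)+\epsilon V_{J^c}(L)$. Hence $\epsilon V_1(L)\subset P_{J^c}$.
\end{proof}

\subsection{Transporting Frobenius}
The inertia groups of $K/k$ above $2$ are finite. Fix a finite subextension $E$ such that $K/E$ is unramified above $2$. Let $\phi_j\in\Gal(K/E)$ be the common Frobenius element of the primes of $E$ above $\fl_j$. It generates an open subgroup of the decomposition group $D_j\subset G$ of $\fl_j$.

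The action of $\phi_j$ on $V_j$ is diophantine. Indeed, let $q$ be the norm of the primes of $E$ above $\fl_j$, let $\pi\in\oo_E$ be a uniformizer at all of them, and let $n$ be the valuation of $4$ there. Every element of the $\fl_j$-component of $\oo_K/4\oo_K$ can be written as $\sum_{i<n}\pi^ib_i^{q^n}$, and $\phi_j$ sends it to $\sum_{i<n}\pi^ib_i^{q^{n+1}}$.

For $2\le j\le r$ put
$$
Q_j:=P_{\{2,\dots,j\}}\cap P_{\{j,\dots,r\}}\subset\cR.
$$

\begin{proposition}
\label{graph}
Every simple submodule of $\cR$ lies in some $Q_j$. The graph of $\phi_j$ on $Q_j$ is diophantine.
\end{proposition}

\begin{proof}
By Lemma \ref{alt}, a simple submodule lies in $P_{\{2,\dots,r\}}$ but not in $P_\emptyset$. Take the least $j\ge2$ for which it lies in $P_{\{2,\dots,j\}}$. By Lemma \ref{alt}(2) it then lies in $P_{\{j,\dots,r\}}$ as well.

For $a,a'\in Q_j$, we claim that $a'=\phi_ja$ if and only if there are $c,c'\in W_{\{2,\dots,j\}}$ whose components satisfy
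$$
c_1=a,\qquad c'_1=a',\qquad c'_j=\phi_jc_j.
$$
If $a'=\phi_ja$, choose $c$ with $c_1=a$ and take $c'=\phi_jc$. Conversely, given $c$ and $c'$, we have $c'-\phi_jc\in W_{\{2,\dots,j-1\}}$. So $a'-\phi_ja$ lies in $P_{\{2,\dots,j-1\}}\cap P_{\{j,\dots,r\}}$, which is zero.
\end{proof}

For $a,a'\in\cR$, let $\Phi_j(a,a')$ be the statement
$$
\text{there is a $\xi\in\cR^\times$ with $\xi,a\xi\in Q_j$ and $a'\phi_j(\xi)=\phi_j(a\xi)$.}
$$
This is diophantine by Proposition \ref{graph}, and it implies $a'=\phi_ja$. We next show that it holds on large subrings. Fix $c\ge1$ such that the closure of $\langle2\rangle$ in $\Z_p^\times$ contains $1+p^c\Z_p$.

\begin{lemma}
\label{subring}
Suppose $L/k$ is cyclic and $\fl_1$ has residue degree at least $p^c$ in $L$. Let $L'$ be the intermediate field with $[L:L']=p^c$. Then there is a $j$ such that $\Phi_j(a,\phi_ja)$ holds for all $a\in\cR(L')$.
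\end{lemma}

\begin{proof}
Let $\chi:\Gal(L/k)\to\bar\F_2^\times$ be a faithful character, and let $P\subset\cR(L)$ be the simple submodule in which $\chi$ occurs. By Proposition \ref{graph}, $P\subset Q_j$ for some $j$.

After extending scalars to $\bar\F_2$, the module $P$ is the sum of the $\chi^i$-eigenspaces with $i$ a power of $2$ modulo $[L:k]$. The ring $\cR(L')$ is the sum of those with $p^c\mid i$. By the choice of $c$, the first set of exponents is stable under adding multiples of $p^c$. So $P$ is an $\cR(L')$-module.

The primes above $\fl_1$ are inert in $L/L'$, so $\cR(L')$ contains all the idempotents of $\cR(L)$. Thus $P$ is the product of its images in the residue fields of $\cR(L)$. These images are all nonzero, since $G$ permutes them transitively. Hence $P$ contains a unit $\xi$, and this $\xi$ works for every $a\in\cR(L')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
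We first check that $K$ has the following property.
\begin{itemize}
\item[$(*)$] For every $b$ there is a cyclic extension $L/k$ in $K$ in which $\fl_1$ has residue degree at least $p^b$, and such that for all $j\ge2$ the orbits of $D_j$ on the primes of $L$ above $\fl_1$ have length at least $p^b$.
\end{itemize}
In case (1), the Grunwald--Wang theorem gives a cyclic extension of degree $p^{2b}$ in which $\fl_1$ has residue degree $p^b$ and the other $\fl_j$ are inert.

In case (2), write $\fl_1^h=(\pi)$ with $h\ge1$, and let $\Gamma$ be the Galois group of the $\Z_p^2$-extension. Class field theory and the $p$-adic logarithm identify $\Gamma\otimes\Q_p$ with $k\otimes\Q_p$. The Frobenius elements $\gamma_1,\gamma_2$ of $\fl_1,\fl_2$ become nonzero rational multiples of $\log\pi$ and $\log\bar\pi$. The sum $h\log2$ and the difference $\log(\pi/\bar\pi)$ of these logarithms are nonzero, and they lie in opposite eigenspaces for conjugation. So $\gamma_1$ and $\gamma_2$ are independent over $\Z_p$. Choose a surjection $\lambda:\Gamma\to\Z_p$ with $\lambda(\gamma_1)=p^b\lambda(\gamma_2)\ne0$. A sufficiently high layer of the corresponding $\Z_p$-extension satisfies $(*)$.

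Now let $M$ be a two-counter machine, and let $\cS_M$ be the system of Lemma \ref{counter}, with unknowns ranging over $\cR$. For $2\le j\le r$, form a system $\cS_{M,j}$ by replacing each term $\sigma a$ with a new unknown $a'$ and adding the condition $\Phi_j(a,a')$. If $\tilde e_0\in\oo_K$ represents the idempotent $e_0$, then $e_0\ne0$ means $(1-\tilde e_0)+\fl_1\oo_K\ne(1)$. This is diophantine by Lemma \ref{nonempty}. So by Lemma \ref{reduce}, the statement that some $\cS_{M,j}$ is solvable can be converted effectively into an instance of Hilbert's Tenth Problem over $\oo_K$.

A solution of $\cS_{M,j}$ gives a solution of $\cS_M$ in some $(\cR(L),\phi_j)$, so $M$ halts. Conversely, suppose $M$ halts. Take $L$ as in $(*)$ with $b$ large, and take $L'$ and $j$ as in Lemma \ref{subring}. The residue degree of $\fl_1$ in $L'$ is at least $p^{b-c}$. The orbits of $\phi_j$ on the primes of $L'$ above $\fl_1$ have length at least $p^b/[E:k]$. By Lemma \ref{counter}(2), $\cS_M$ has a solution in $(\cR(L'),\phi_j)$, and by Lemma \ref{subring} this gives a solution of $\cS_{M,j}$. Thus the halting problem reduces to Hilbert's Tenth Problem over $\oo_K$.
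\end{proof}

\section{Limits of the method}

Our theorems do not settle Question \ref{q1} in general. The hypothesis $d\ge3$ is needed in \S\ref{inv} because the places above $\fq$ form a space of dimension $d-1$, and the tiling argument requires two dimensions. Commutativity is needed so that a single Frobenius element fixes all the places above a prime. In particular, we obtain nothing for the constructible numbers, whose first-order theory is shown to be undecidable in \cite{MRS1}.

\begin{question}
Is Hilbert's Tenth Problem undecidable over the ring of integers of $\Q(A[p^\infty])$, when $A/\Q$ is an elliptic curve without complex multiplication?
\end{question}

The solutions that we construct lie in layers whose degrees grow with the size of the picture or computation being encoded. So the method does not produce an infinite diophantine subset of a fixed number field.

\begin{question}
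Is $\Z$ diophantine over $\oo_K$ for the fields of Theorems \ref{thm:main} and \ref{thm:max}?
\end{question}

\end{document}
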